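\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{propn}[lemma]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{\bf On the denominators of mirror maps and of modular forms on non-arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the mirror map $q(t)$ of an irreducible second order differential equation of geometric origin has its coefficients in a finitely generated ring if, and only if, $j(cq(t))$ is an algebraic function for some $c\neq0$. Similarly, a cusped Fuchsian group with a modular embedding, for example the Veech group of any Teichm\"uller curve, is arithmetic as soon as one nonconstant modular form has its Fourier coefficients in such a ring. In the non-arithmetic case we determine, with finitely many exceptions, the primes in the denominators of every form with algebraic coefficients. For each such prime we find the exact valuations of the coefficients along an arithmetic progression.
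\end{abstract}

\section{Introduction}

Let $X$ be a compact Riemann surface, let $t\in\C(X)$ be a local parameter at a point $P$, and put $\theta=t\,d/dt$. Consider a Fuchsian equation
\begin{equation}\label{DE}
\theta^2y+A\theta y+By=0,\qquad A,B\in\C(X),
\end{equation}
with irreducible monodromy. We assume that at $P$ it has two solutions whose ratio is $\log t+\ell(t)$ with $\ell\in t\C\{t\}$. Its \emph{mirror map} is
\[
q=t\exp\ell(t).
\]
The equation is of \emph{geometric origin} if, on some Zariski open $U\subseteq X$ and up to a twist of rank one, its local system of solutions is a subquotient of $R^n\varpi_*\C$ for a smooth projective family $\varpi:Y\rightarrow U$.

A lattice $\Gamma\subseteq PSL(2,\R)$ with a cusp gives an equation (\ref{DE}) on the compactification of $\Gamma\backslash\HH$, namely its uniformizing equation. Place the cusp at $\infty$ with width $1$. Then $q$ is a constant multiple of $e^{2\pi iz}$, $z\in\HH$, and any multiple can be obtained by rescaling $t$. By a \emph{modular form} we mean a meromorphic modular form of even weight, possibly $0$, which is holomorphic at $\infty$. It has an expansion
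\begin{equation}\label{qexp}
f=\sum_{n\geq0}a_nq^n .
\end{equation}

We say that a series is of \emph{finite type} if its coefficients lie in a finitely generated subring of $\C$. This is unaffected by rescaling the variable. For coefficients in a number field, it means that only finitely many primes occur in the denominators. Modular forms on subgroups of finite index in $PSL(2,\Z)$ are of finite type \cite{AS}. The theorem of Calegari, Dimitrov and Tang \cite{CDT} picks out the congruence forms among them by the boundedness of their denominators. We are concerned with the preceding step, which is to recognize the modular group itself.

\medskip
\noindent
Problem: Does every mirror map of finite type, and every nonconstant modular form of finite type, come from the modular group?

\medskip
The answer is known in the hypergeometric case. The denominators attached to non-arithmetic triangle groups were studied by Wolfart \cite{W}. The hypergeometric mirror maps of finite type were classified by Roques \cite{Ro} and by Movasati and Shokri \cite{MS1}, who point out the connection with arithmeticity. In \cite{MS2} the latter authors find the primes at which the Hauptmodul of a triangle group is integral, and ask for a geometric description of their result. Beyond triangle groups, Bouw and M\"oller \cite{BM} proved integrality results in the variable $t$ for Teichm\"uller curves of genus $2$. M\"oller and Zagier \cite{MZ} studied the arithmetic of the $q$-expansions on these curves.

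We solve the Problem for all equations of geometric origin, and for all groups with a modular embedding. We do not remove these hypotheses; see Section 5. Write $j(q)=q^{-1}+744+\cdots$ for the modular invariant.

\medskip
\noindent
{\bf Theorem 1} Suppose that (\ref{DE}) is of geometric origin. Its mirror map is of finite type if, and only if, $j(cq(t))$ is algebraic over $\C(t)$ for some $c\in\C^*$.

\medskip
Modular embeddings were introduced by Cohen and Wolfart \cite{CW}, and we recall the definition in Section 3. Every triangle group has one \cite{CW}, and so does the Veech group of every Teichm\"uller curve, in any genus \cite{Mo}. Let $F\subseteq\R$ be the invariant trace field of $\Gamma$, which is generated by the squares of the traces. If $p$ is unramified in $F$ and $\nu$ extends the $p$-adic valuation to $\Qb\subseteq\C$, let $\sigma_\nu:F\rightarrow\Qb$ be the restriction of the inverse of a Frobenius element at $\nu$. Thus $\sigma_\nu=\id$ exactly when the completion of $F$ at $\nu$ is $\Q_p$.

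\medskip
\noindent
{\bf Theorem 2} Suppose that $\Gamma$ has a cusp and a modular embedding. Let (\ref{qexp}) be a nonconstant modular form on $\Gamma$.
\begin{itemize}
\item[(a)] $f$ is of finite type if, and only if, $\Gamma$ is arithmetic.
\item[(b)] Suppose that the $a_n$ are algebraic, and let $r$ be the least positive index with $a_r\neq0$. There are positive integers $m_\sigma$, one for each embedding $\sigma\neq\id$ of $F$ and independent of $f$, such that the following holds for all large $p$ and all $\nu$ above $p$. If $\sigma_\nu=\id$ then every $a_n$ is $\nu$-integral. If $\sigma_\nu=\sigma\neq\id$ then
\begin{equation}\label{main}
\nu(a_{r+pm_\sigma n})=-\nu(p^nn!)\qquad(n\geq0).
\end{equation}
\end{itemize}

\medskip
So, apart from a finite set, the primes in the denominators of $f$ are those which do not split completely in $F$, and each of them occurs to unbounded powers.

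The proof has a geometric part and a $p$-adic part. We first map the curve to a Hilbert modular variety, and deduce that
\[
q=t\,e^{h}\,u_1^{\beta_1}\cdots u_d^{\beta_d},
\]
where $h$ and the $u_i$ are of finite type and the $\beta_i$ form a basis of $F$. The idea of expressing $q$ through the Fourier variables of a Hilbert modular surface is due to M\"oller and Zagier \cite{MZ}. We then use the Dieudonn\'e--Dwork lemma, the usual tool for mirror maps, to split off an integral factor. The remaining factor has one $p$-adically dominant term, and we show that this term survives inversion and substitution of power series. Formulas of the shape (\ref{main}), also obtained by isolating a dominant term, were proved by Mason \cite{Ma} for vector-valued forms on $SL(2,\Z)$.

Section 2 lists the results that we quote. Section 3 establishes the product formula for $q$, and Section 4 contains the $p$-adic calculation and the proofs of the Theorems. Some consequences are noted in Section 5.

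\section{Background}

We use the following properties of series of finite type, in one or several variables. They are closed under sums, products, derivatives and substitution. The inverse of a formal change of coordinates of finite type is of finite type, since we need only adjoin the inverse of its Jacobian at the origin. If $G_1=G_2G_3$ with $G_1$ and $G_2\neq0$ of finite type, then so is $G_3$. To see this, order the monomials by degree and then lexicographically, and solve for the coefficients of $G_3$ in turn; one divides only by the first nonzero coefficient of $G_2$. Finally, by Eisenstein's theorem, an element of $\C((t))$ which is algebraic over $\C(t)$ is of finite type.

\medskip
Let $F$ be a totally real field of degree $d$. Let $\Lambda$ be the principal congruence subgroup of level $3$ in $SL(2,\OO_F)$, and put $\mathcal{M}=\Lambda\backslash\HH^d$. The coordinates $\tau_\sigma$ on $\HH^d$ are indexed by the embeddings of $F$.

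Fix a smooth projective toroidal compactification $\overline{\mathcal{M}}$ \cite{AMRT}. In the fan at the cusp $\infty$, choose a closed cone of dimension $d$ which contains $1$. It is spanned by a $\Z$-basis $\beta_1,\dots,\beta_d$ of $3\OO_F$ consisting of totally positive elements. Let $\mu_1,\dots,\mu_d$ be the dual basis for the trace form. As $1=\sum\Tr(\mu_i)\beta_i$, the rational numbers $\Tr(\mu_i)$ are nonnegative and not all zero. Set
\[
q_i=\exp\Big(2\pi\sqrt{-1}\sum_\sigma\sigma(\mu_i)\tau_\sigma\Big).
\]
We need three standard facts.

\begin{itemize}
\item[(H1)] The $q_i$ give a chart at the boundary. That is, the projection $\HH^d\rightarrow\mathcal{M}$ induces a local isomorphism from a neighbourhood of $\{q_1\cdots q_d=0\}\subseteq\C^d$ to $\overline{\mathcal{M}}$ \cite{AMRT}.
\item[(H2)] Every rational function on $\overline{\mathcal{M}}$ is a quotient of holomorphic Hilbert modular forms on $\Lambda$ of the same parallel weight \cite{BB}. The Fourier coefficients of each such form lie in a finitely generated ring \cite{Ra}.
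\item[(H3)] A holomorphic map from a smooth algebraic curve to $\mathcal{M}$ is algebraic \cite{Bo}.
\end{itemize}

We also use a theorem of Deligne (\cite{De}, 1.12--1.13). For a smooth projective family $\varpi$ over an algebraic curve, $R^n\varpi_*\C$ is semisimple and each irreducible constituent underlies a polarized complex variation of Hodge structure.

\medskip
Lastly, let $p$ be odd and let $K$ be a finite unramified extension of $\Q_p$, with ring of integers $\OO$ and Frobenius $\varphi$. Put $\Phi(\sum b_nt^n)=\sum\varphi(b_n)t^{pn}$. The Dieudonn\'e--Dwork lemma \cite{Dw} states that for $u\in1+tK[[t]]$,
\begin{equation}\label{dwork}
u\in1+t\OO[[t]]\quad\Longleftrightarrow\quad(1-\Phi/p)\log u\in t\OO[[t]].
\end{equation}

\section{The trace field and the mirror map}

Let $U\subseteq X$ be a Zariski open set on which (\ref{DE}) is nonsingular, with universal cover $\widetilde U$ and fundamental group $\pi$. The function $z=(\log q)/2\pi i$ continues to a meromorphic function on $\widetilde U$, and
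\[
z\circ\gamma=\rho(\gamma)z\qquad(\gamma\in\pi)
\]
for a homomorphism $\rho:\pi\rightarrow PGL(2,\C)$. The loop $\gamma_0$ around $P$ acts by $T:z\mapsto z+1$. By irreducibility there is $\gamma_1$ with $\rho(\gamma_1)\infty\neq\infty$. We add a constant to $z$ so that
\[
\rho(\gamma_1)\infty=0 .
\]
Let $F$ be the field generated by the numbers $\tr\,\Ad\rho(\gamma)$. For a uniformizing equation this is the invariant trace field of $\Gamma$.

\begin{lemma}\label{field}
$\rho(\pi)\subseteq PGL(2,F)$.
\end{lemma}
{\bf Proof} Let $N,N'\in\mathfrak{sl}_2(\C)$ be the logarithms of $T$ and $\rho(\gamma_1\gamma_0\gamma_1^{-1})$. Then
\[
N=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad N'=\begin{pmatrix}0&0\\b&0\end{pmatrix},\quad b\neq0.
\]
The operators $\mathrm{ad}\,N$, $\mathrm{ad}\,N'$ and $\mathrm{ad}[N,N']$ belong to the $\Q$-algebra spanned by $\Ad\rho(\pi)$, on which the trace takes values in $F$. Hence $4b=\tr(\mathrm{ad}\,N\,\mathrm{ad}\,N')\in F$, so that $N,N',[N,N']$ is a basis of $\mathfrak{sl}_2(F)$. For the same reason, the Killing form pairs $\Ad\rho(\gamma)\mathfrak{sl}_2(F)$ with $\mathfrak{sl}_2(F)$ into $F$. So $\Ad\rho(\gamma)$ preserves $\mathfrak{sl}_2(F)$, as required. $\hfill\Box$

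\bigskip
We say that (\ref{DE}) has a \emph{modular embedding} if the following hold:
\begin{itemize}
\item[(i)] $F$ is a totally real number field, and each $\tr\,\Ad\rho(\gamma)$ lies in $\OO_F$;
\item[(ii)] for each $\sigma:F\rightarrow\R$ there is a holomorphic map $\tau_\sigma:\widetilde U\rightarrow\C\setminus\R$ such that $\tau_\sigma\circ\gamma=\sigma(\rho(\gamma))\tau_\sigma$ for all $\gamma\in\pi$.
\end{itemize}
A group $\Gamma$ has a modular embedding if the uniformizing equation of some subgroup of finite index has one. For a uniformizing equation we always take $\tau_{\id}=z$.

\begin{lemma}\label{geom}
An equation of geometric origin has a modular embedding, after shrinking $U$.
\end{lemma}
{\bf Proof} This is well known; compare \cite{Mo}. Let $V$ be a constituent of $R^n\varpi_*\C$ of rank $2$ with projective monodromy $\rho$. Because $R^n\varpi_*\C$ is defined over $\Z$, the eigenvalues of monodromy on $V$ are algebraic units. So the numbers $\tr\,\Ad\rho(\gamma)$ are algebraic integers. Every conjugate of $V$ under $\mathrm{Aut}(\C)$ is again a constituent. There are only finitely many constituents, so $F$ is a number field.

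Given $\sigma:F\rightarrow\C$, take a conjugate of $V$ with projective monodromy $\sigma\rho$. It underlies a polarized variation of Hodge structure. The flat Hermitian form is indefinite, because $\gamma_0$ does not act semisimply. The Hodge decomposition therefore consists of two lines of opposite signs, and the one of higher Hodge degree varies holomorphically. It defines a $\sigma\rho$-equivariant holomorphic map $\tau_\sigma$ from $\widetilde U$ to the complement in $\mathbb{P}^1(\C)$ of the circle of isotropic lines.

This circle is invariant under $T$, so it is a horizontal line together with $\infty$. It is also invariant under $\sigma(\rho(\gamma_1))$, so it contains $0$. Thus it is $\mathbb{P}^1(\R)$. This gives (ii), and shows that $\sigma(F)\subseteq\R$. $\hfill\Box$

\bigskip
For the rest of this Section we assume that (\ref{DE}) has a modular embedding.

\begin{lemma}\label{cusp}
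Each $\tau_\sigma$ takes values in $\HH$, and near $P$
\[
2\pi i\tau_\sigma=\log t+c_\sigma+\ell_\sigma(t),\qquad c_\sigma\in\C,\quad\ell_\sigma\in t\C\{t\}.
\]
The map $(\tau_\sigma)_\sigma$ induces an algebraic map from a finite cover of $U$ to $\mathcal{M}$.
\end{lemma}
{\bf Proof} On a punctured disc around $P$, the function $\exp(2\pi i\tau_\sigma)$ is single-valued and nowhere zero, with winding number $1$. Either it or its reciprocal is bounded by $1$. The reciprocal has negative winding number and so cannot be bounded. Hence $\tau_\sigma$ maps to $\HH$, and $\exp(2\pi i\tau_\sigma)$ extends with a simple zero at $P$.

The matrices $g^2/\det g$, for $g\in GL(2,F)$ lying over $\rho(\pi)$, generate a subgroup of $SL(2,F)$. Its image has finite index in the finitely generated group $\rho(\pi)$. This subgroup is absolutely irreducible and has integral traces by (i), so it spans an $\OO_F$-order in $M_2(F)$. The groups of units of norm one in any two orders are commensurable. Therefore a subgroup of finite index in $\pi$ maps into the image of $\Lambda$, and (H3) applies. $\hfill\Box$

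\begin{propn}\label{units}
There are series $u_1,\dots,u_d\in1+t\C[[t]]$ of finite type such that, for every $\sigma$,
\[
\ell_\sigma=\sum_{i=1}^d\sigma(\beta_i)\log u_i .
\]
\end{propn}
{\bf Proof} Put $u_i=\exp\sum_\sigma\sigma(\mu_i)\ell_\sigma$. The displayed identity follows from the duality of the two bases. Along the map $(\tau_\sigma)_\sigma$ we have
\[
q_i=C_i\,t^{\Tr(\mu_i)}u_i(t),\qquad C_i\in\C^*.
\]
For a suitable root $s=t^{1/n}$ these are holomorphic functions of $s$. At $s=0$ they give a point $x\in\C^d$ with at least one zero coordinate, say $x_1=0$.

The Fourier expansion of a Hilbert modular form is $\sum_\mu b_\mu\prod_iq_i^{\Tr(\mu\beta_i)}$, where $\mu$ runs over $0$ and the totally positive elements of $\bigoplus\Z\mu_i$. As $\beta_1$ is totally positive, only finitely many terms have a given exponent of $q_1$. So by (H2) the Taylor series of the form at $x$ is of finite type. By the remark on quotients in Section 2, the same is true of any rational function on $\overline{\mathcal{M}}$ which is regular at the image of $x$.

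Choose rational functions $g_1,\dots,g_d$ which are local coordinates centred at that point. By (H1) we may invert their Taylor series. Thus each $q_i$ is a power series of finite type in $g_1,\dots,g_d$. By Lemma \ref{cusp} the $g_i$ pull back to algebraic functions of $s$, which are of finite type. Hence $q_i(s)$ is of finite type, and so is $u_i$. $\hfill\Box$

\bigskip
Now put
\[
\psi_\sigma=\ell-\ell_\sigma,\qquad h=\psi_{\id}.
\]
Proposition \ref{units} gives
\begin{equation}\label{product}
q=t\exp\Big(h+\sum_i\beta_i\log u_i\Big),\qquad
\psi_\sigma=h+\sum_i(\beta_i-\sigma(\beta_i))\log u_i .
\end{equation}
For a uniformizing equation, $h=0$.

\begin{lemma}\label{psi}
If $\sigma\neq\id$ then $\psi_\sigma\neq0$.
\end{lemma}
{\bf Proof} If $\psi_\sigma=0$ then $\tau_\sigma-z$ is constant. Then $\rho$ and $\sigma\rho$ are conjugate by a translation, so $\sigma$ fixes every $\tr\,\Ad\rho(\gamma)$. These numbers generate $F$. $\hfill\Box$

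\begin{lemma}\label{hfin}
The series $h$ is of finite type.
\end{lemma}
{\bf Proof} Write $\tau=\tau_{\id}$. We may assume that $\tau\neq z$. Consider
\[
S=\frac{\theta\tau}{\tau-z}-\frac{\theta^2\tau}{2\theta\tau}.
\]
Apply to both $\tau$ and $z$ a M\"obius transformation with bottom row $(c,d)$. Each of the two fractions then changes by $-c\,\theta\tau/(c\tau+d)$. So $S$ is independent of the projective coordinate, and it is a single-valued meromorphic function on $U$.

Let $s$ be a local parameter at a point of $X\setminus U$. Since $\tau$ takes values in a disc, the Schwarz lemma shows that the local monodromy is parabolic, elliptic or trivial. In the parabolic case, a suitable projective coordinate gives $\tau=b\log s+G(s)$ with $G$ holomorphic, as in Lemma \ref{cusp}. In the other cases we take a coordinate on the disc centred at a fixed point, and obtain $\tau=s^aG(s)$. The function $z$ has the same monodromy and (\ref{DE}) is Fuchsian, so $z$ has the same form with a meromorphic function in place of $G$. In all cases $S$ is meromorphic at $s=0$. Thus $S\in\C(X)$, and its expansion at $P$ is of finite type.

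The series $\lambda=2\pi i\,\theta\tau=1+\sum\beta_i\,\theta u_i/u_i$ is also of finite type. Therefore so is
\[
2\pi i(z-\tau)=-\frac{\lambda}{S+\theta\lambda/(2\lambda)},
\]
and this differs from $h$ by a constant. $\hfill\Box$

\section{Proofs of Theorems 1 and 2}

We begin with the local calculation. Let $K,\OO,\varphi,\Phi$ be as in Section 2, and normalize the valuation by $\nu(p)=1$.

\begin{propn}\label{local}
Let $\beta_i\in\OO$, $u_i\in1+t\OO[[t]]$ and $h\in t\OO[[t]]$. Put
\[
q=t\exp\Big(h+\sum_i\beta_i\log u_i\Big),\qquad\psi=h+\sum_i(\beta_i-\varphi^{-1}(\beta_i))\log u_i .
\]
\begin{itemize}
\item[(a)] If $\psi=0$ then $q\in t+t^2\OO[[t]]$.
\item[(b)] Suppose that $\psi=c_mt^m+\cdots$, with $c_m$ a unit and $p\geq3m$. Then the coefficient of $t^{1+pmn}$ in $q$ has valuation $-\nu(p^nn!)$ for all $n\geq0$.
\item[(c)] Under the hypotheses of (b), let $g\in t^r\OO[[t]]^*$ with $r\geq1$ and $p\nmid r$, and write $g=\sum a_nq^n$. Then $\nu(a_{r+pmn})=-\nu(p^nn!)$ for all $n\geq0$.
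\end{itemize}
\end{propn}
{\bf Proof} Put $\ell=\log(q/t)$. A direct calculation gives
\[
(1-\Phi/p)\ell=G-\Phi\psi/p,\qquad G=h+\sum_i\beta_i(1-\Phi/p)\log u_i,
\]
and $G\in t\OO[[t]]$ by (\ref{dwork}). The operator $1-\Phi/p$ is invertible on $tK[[t]]$. Hence
\begin{equation}\label{split}
q=ye^w,\qquad y=t\exp\big((1-\Phi/p)^{-1}G\big),\qquad w=-\sum_{k\geq1}p^{-k}\Phi^k\psi .
\end{equation}
By (\ref{dwork}) again, $y\in t+t^2\OO[[t]]$. This proves (a).

\medskip
Now assume the hypotheses of (b). Put $M=pm$, $c=-\varphi(c_m)$ and $E(n)=\nu(p^nn!)$. For a variable $x$, put $\xi=x^M/p$ and
\[
\DD_x=\Big\{\sum_{N\geq0}b_Nx^N\ \Big|\ \nu(b_N)\geq-E(\lfloor N/M\rfloor)\Big\}.
\]
This is the $x$-adic closure of the $\OO[[x]]$-span of the $\xi^n/n!$. It is a ring, and $\exp(\xi\DD_x)\subseteq\DD_x$. Call a series \emph{special in $x$} if it lies in $\xi(c+x\DD_x)$. We record four properties.

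\begin{itemize}
\item[(1)] If $W$ is special and $b\in\Z$, then $e^{bW}\in e^{bc\xi}+x\DD_x$. This follows on expanding the exponential.

\item[(2)] Let $a$ be a unit and $p\nmid b$. In any element of $ae^{bc\xi}+x\DD_x$, the coefficient of $x^{Mn}$ has valuation exactly $-E(n)$. Indeed, the first summand contributes $a(bc)^n/(p^nn!)$. The second contributes nothing if $n=0$, and otherwise a term of valuation at least $-E(n-1)>-E(n)$.

\item[(3)] If $W$ is special and $p\mid b$, then $e^{bW}\in1+x\DD_x$. Indeed, for $n\geq1$ the coefficient of $x^{Mn}$ in $e^{bc\xi}$ has valuation at least $-\nu(n!)$. This is at least $-E(n-1)$, because $\nu(n)\leq n-1$.

\item[(4)] For $\delta\in\DD_x$, the substitution $x\mapsto x\delta$ preserves $\DD_x$ and $x\DD_x$, since it multiplies $x^a\xi^n/n!$ by $\delta^{a+Mn}$. If also $\delta^M\in1+x\DD_x$, then it takes special series to special series.
\end{itemize}

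We claim that $w=\sum w_Nt^N$ is special in $t$. Since $\theta\psi\in\OO[[t]]$, the coefficient of $t^n$ in $\psi$ has valuation at least $-\nu(n)$. So (\ref{split}) shows that $\nu(w_N)\geq-\nu(N)$, that $w_N=0$ for $N<M$, and that $w_M=c/p$. It remains to check that
\[
\nu(pw_N)\geq-E\big(\lfloor(N-M-1)/M\rfloor\big)\qquad(N>M).
\]
This is clear if $\nu(N)\leq1$. If $k=\nu(N)\geq2$, then
\[
N/M\geq p^{k-1}/m\geq3p^{k-2}\geq k+1 .
\]
The integer part above is then at least $k-1$, while $\nu(pw_N)\geq-(k-1)$. This proves the claim. By (1) we get $q/t=(y/t)e^w\in e^{c\xi}+t\DD_t$, and (b) follows from (2).

\medskip
For (c) we change variables twice. Since $t/y\in1+y\OO[[y]]$, property (4) shows that $w$ is special in $y$. Write $w=W(y)$ and $y=q\delta(q)$. By (\ref{split}), $\delta$ is the fixed point of the $q$-adic contraction
\[
\delta\longmapsto\exp(-W(q\delta)).
\]
This map preserves the closed set $\DD_q$, so $\delta\in\DD_q$. By (3) and (4),
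\[
\delta^M=e^{-Mw}\in1+y\DD_y\subseteq1+q\DD_q .
\]
Another application of (4) shows that $w$ is special in $q$.

Finally, $g\in y^r(a_r+y\OO[[y]])$ with $a_r$ a unit, and $y=qe^{-w}$. Therefore, with $\xi=q^M/p$,
\[
q^{-r}g\in e^{-rw}(a_r+q\DD_q)\subseteq a_re^{-rc\xi}+q\DD_q .
\]
Now (c) follows from (2). $\hfill\Box$

\bigskip
To apply the Proposition we specialize the complex coefficients in (\ref{product}). Suppose that (\ref{DE}) has a modular embedding. Whenever $\psi_\sigma\neq0$, let $m_\sigma$ be its order of vanishing. By Proposition \ref{units} and Lemma \ref{hfin}, there is a finitely generated ring $R\subseteq\C$ which contains
\begin{itemize}
\item all the $\sigma(\beta_i)$, and the coefficients of $h$ and the $u_i$;
\item the leading coefficient of each nonzero $\psi_\sigma$, and its inverse.
\end{itemize}
We are free to enlarge $R$. By the Nullstellensatz there is a homomorphism of $\Qb$-algebras
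\[
\iota:\Qb[R]\rightarrow\Qb .
\]
It maps $R$ into $\OO_L[1/N]$ for some Galois number field $L\supseteq F$ and some $N\geq1$. It preserves the identities (\ref{product}), fixes the $\sigma(\beta_i)$, and takes units of $R$ to units.

Let $p$ be large, let $\nu$ lie above $p$, and let $K$ be the completion of $L$ at $\nu$. Then $\varphi^{-1}(\beta_i)=\sigma_\nu(\beta_i)$. So Proposition \ref{local} applies to $\iota(q)$ with
\begin{equation}\label{apply}
\psi=\iota(\psi_\sigma),\qquad\sigma=\sigma_\nu .
\end{equation}
If $\psi_\sigma=0$ we are in case (a). Otherwise (b) and (c) apply with $m=m_\sigma$. By Chebotarev's theorem, each embedding of $F$ occurs as $\sigma_\nu$ above infinitely many primes $p$.

\bigskip
\noindent
{\bf Proof of Theorem 1} Suppose first that $j(cq(t))$ is algebraic. Then its reciprocal is of finite type. The series $1/j(x)\in x+x^2\Z[[x]]$ has a compositional inverse over $\Z$, so $q(t)$ is of finite type.

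Conversely, let $q(t)$ be of finite type. Lemma \ref{geom} provides a modular embedding, and we choose $R$ to contain the coefficients of $q$. Then $\iota(q)$ is integral above every large prime. By (\ref{apply}) and Proposition \ref{local}(b), every $\psi_\sigma$ must vanish. Lemma \ref{psi} now gives $F=\Q$, and $\psi_{\id}=0$ gives
\[
\exp(2\pi i\tau_{\id})=cq,\qquad c=\exp(c_{\id}).
\]
Since $F=\Q$, the variety $\mathcal{M}$ is the modular curve of level $3$. By Lemma \ref{cusp}, the modular invariant pulls back to a rational function on a finite cover of $U$. This function is $j(cq(t))$. $\hfill\Box$

\bigskip
\noindent
{\bf Proof of Theorem 2} Assume first that the uniformizing equation of $\Gamma$ itself has a modular embedding. Then $h=0$, and $\psi_\sigma\neq0$ exactly when $\sigma\neq\id$.

If $f$ has weight $2k$, then $f\,(dq/q)^k$ is a rational $k$-differential on $X$. Hence
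\[
f=f_1\cdot(\theta\log q)^{-k}=f_1\cdot\Big(1+\sum_i\beta_i\frac{\theta u_i}{u_i}\Big)^{-k},\qquad f_1\in\C(X).
\]
So $f$ is of finite type \emph{as a series in $t$}. Let $r$ be the least positive index with $a_r\neq0$. Enlarge $R$ to contain $a_r^{-1}$ and the coefficients of $f$ in the variable $t$. For large $p$, the series $g=\iota(f-a_0)$ then satisfies the condition on $g$ in Proposition \ref{local}(c). The $a_n$ lie in $\Q[R]$, and the expansion of $g$ in powers of $\iota(q)$ has coefficients $\iota(a_n)$, $n\geq1$.

Consequently, for large $p$, all the $\iota(a_n)$ are $\nu$-integral if $\sigma_\nu=\id$, and they satisfy (\ref{main}) otherwise. When the $a_n$ are algebraic we have $\iota(a_n)=a_n$. This proves (b).

By the proof of Lemma \ref{cusp}, $F=\Q$ implies that $\Gamma$ is arithmetic. The converse holds because $F$ depends only on the commensurability class of $\Gamma$. If $F=\Q$ then $q=tu_1^3$ is of finite type, and hence so is $f$ as a series in $q$. Suppose that $F\neq\Q$ and that (\ref{qexp}) is of finite type. We may then take $R$ to contain every $a_n$, so that the $\iota(a_n)$ are integral above all large primes. This contradicts (\ref{main}), and (a) follows.

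In general we apply the above to a subgroup of finite index, in which the cusp has some width $b$. This leaves $F$ unchanged and replaces $q$ by $q^{1/b}$. Part (a) and the integrality assertion are unaffected. Formula (\ref{main}) is obtained for the coefficients of $q^{r+pm'_\sigma n/b}$, for certain integers $m'_\sigma$. These coefficients are nonzero, so $b\mid pm'_\sigma$. For large $p$ this gives $b\mid m'_\sigma$, and we take $m_\sigma=m'_\sigma/b$. $\hfill\Box$

\section{Concluding remarks}

For the Hecke triangle group $(2,n,\infty)$ we have $F=\Q(\cos(2\pi/n))$. The large primes absent from the denominators are therefore those with $p\equiv\pm1\pmod n$, in agreement with \cite{MS2}. For all triangle groups, Theorem 2 identifies the congruence conditions of \cite{MS2} as the splitting law of $F$, the field of real multiplication of the associated abelian varieties. For a Teichm\"uller curve with trace field $\Q(\sqrt D)\neq\Q$, the large primes in the denominators are exactly the inert ones.

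\medskip
In the non-arithmetic case of Theorem 2(b), let $D_n$ be the least positive integer for which $D_na_0,\dots,D_na_n$ are algebraic integers. Put $m=\max_\sigma m_\sigma$. By (\ref{main}), each large prime $p$ which does not split completely in $F$ divides $D_n$ to at least the power $\lfloor(n-r)/(pm)\rfloor$. These primes have density at least $1/2$, so
\[
\log D_n\gg n\log n .
\]
On subgroups of finite index in the modular group, by contrast, Eisenstein's theorem gives $\log D_n=O(n)$.

The proof of Theorem 1 also gives more than was stated. If the coefficients of the mirror map are algebraic, then its $p$-integrality on a set of primes of density greater than $1/2$ already forces $j(cq(t))$ to be algebraic. The Hecke group $(2,5,\infty)$ shows that $1/2$ cannot be lowered.

\medskip
The Problem remains open for equations which are not known to be of geometric origin. Suppose that (\ref{DE}) is defined over a number field and has a mirror map of finite type. Then $(\theta\log q)^{-1/2}$ is a $G$-function which solves a projectively equivalent equation. The Bombieri--Dwork conjecture therefore predicts that the hypothesis of Theorem 1 holds automatically. Our argument does not prove this, since the series $u_i$ come from the Hilbert modular variety.

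\end{document}
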